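# Pólya's Conjecture for Thin Waveguides and Convex Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pólya's conjecture states that the leading term of Weyl's law bounds the Dirichlet counting function at every energy. We prove it for all eigenvalues of sufficiently thin generalised quantum waveguides. The cross-sections are arbitrary if the base has dimension at least two; over a curve they must satisfy the conjecture themselves. For convex domains in $\mathbb R^n$ we prove it at all energies above $C_n(\text{inradius})^{-2}$. In the plane, it follows that the conjecture holds for all eigenvalues of all sufficiently elongated convex domains, and for the $m$-th eigenvalue of every convex domain once $m$ exceeds an absolute constant. The main tool is a Weyl law that is uniform in the domain. No assumption on periodic billiard trajectories is needed.

## 1 Introduction

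Let $\lambda_1\le\lambda_2\le\dots$ be the Dirichlet eigenvalues of a bounded domain $\Omega\subset\mathbb R^n$, $n\ge2$, and let $c_n$ be $(2\pi)^{-n}$ times the volume of the unit ball. Pólya conjectured that
$$m\le c_n|\Omega|\lambda_m^{n/2}\qquad\text{for all }m, \tag{1}$$
and proved this for tiling domains [Pol61]. It is also known for balls, sectors, annuli and spherical shells [FLPS23, FLPS25, Li26], for certain products, including thin ones [Lap97, HW24], and for some domains built from tiles [JL25]. These proofs use tilings or separation of variables. For general domains (1) is known up to a constant factor [Ber72, LY83], which in the plane has recently been improved to $3/2$ [Spe26].

Haag, Lampart and Teufel [HLT15] introduced generalised quantum waveguides. These are thin domains fibred over a submanifold $B$, with cross-sections that may change along $B$. They described the bottom of the spectrum by an adiabatic operator on $B$ attached to the lowest transverse level. Such domains in general neither tile nor separate, but their adiabatic structure suggests (1).

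Consider a strip of unit width around a closed plane curve with curvature of order $\varepsilon$. Each transverse level $\pi^2j^2$ contributes a one-dimensional band. The adiabatic prediction for the number of eigenvalues below $\lambda$, per unit length, is therefore
$$\frac1\pi\sum_{j\ge1}(\lambda-\pi^2j^2)_+^{1/2}<\frac{\lambda}{4\pi}.$$
The margin in this inequality is of order $\sqrt\lambda$. Neglecting the curvature, however, changes eigenvalues by a factor $1+O(\varepsilon)$, and this error exceeds the margin once $\lambda\gg\varepsilon^{-2}$. So we are led to ask: *can the counting function be controlled, to the precision of its boundary term, uniformly in both the energy and the domain?*

We show that it can, and deduce (1)

(i) for all eigenvalues of thin waveguides, under the condition on the cross-sections stated above;

(ii) for all eigenvalues of sufficiently flat convex domains;

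(iii) for all convex domains above an energy that depends only on the inradius and the dimension.

For a fixed smooth domain, the sharp remainder in Weyl's law goes back to Seeley [See80]. Ivrii [Ivr80] obtained the second term when periodic trajectories have measure zero, which gives (1) above a threshold depending on the domain. Safarov [Saf88] described the contribution of periodic trajectories, and Section 5.3 is modelled on his formula. Rougher boundaries are treated in [BI03, NS05]. The closest uniform results known to us are those of Frank and Larson [FL24, FL25], who treat Riesz means of positive order on convex domains, including collapsing ones. Our estimates concern the counting function itself.

Section 2 sets up the geometry and Section 3 states the results. Section 4 contains two local estimates, which Section 5 applies at high energies. Section 6 treats bounded energies by the adiabatic limit and concludes.

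## 2 Waveguides and Admissible Domains

We write $\mathbb B(x,t)$ for balls, $\mathbb B_t=\mathbb B(0,t)$, and $r_\Omega$ for the inradius. For a bounded smooth domain, $\nu$ is the outer normal and $\delta(x)$ the distance to $\partial\Omega$. For $x\in\Omega$, let $r(x)$ be the supremum of the radii $\le1$ of open balls in $\Omega$ that contain $x$. The number
$$\beta(x,\tau)=\min_{|e|=1}\ \sup\{|e\cdot\nu(z)|: z\in\partial\Omega\cap\mathbb B(x,8\tau)\}$$
measures how far $\Omega$ is from a cylinder near $x$. We put $\sup\emptyset=0$.

**Definition 2.1** (cf. [HLT15]). Let $B\subset\mathbb R^n$ be a closed smooth submanifold of dimension $1\le d<n$. A *massive waveguide* over $B$ is a smooth subbundle of the normal bundle whose fibres are the closures of bounded smooth domains $F_y\subset \mathsf N_yB$. For small $\varepsilon$ it defines the domain
$$\mathcal T^\varepsilon=\{y+\varepsilon v: y\in B,\ v\in F_y\}.$$

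**Definition 2.2.** A bounded smooth domain is *$A$-admissible* if the following hold for all $x\in\Omega$ and $\tau>0$.

1. On $\mathbb B(x,8\tau)$ there is a vector field $Y$ with $|Y|+\tau|\nabla Y|\le A(1+\tau/r(x))$ and $Y\cdot\nu\ge1$ on $\partial\Omega$. Moreover $|\{\delta\le\sigma\}\cap\Omega\cap\mathbb B(x,8\tau)|\le A(1+\tau)\sigma\tau^{n-1}$ for all $\sigma>0$.
2. $|\nu(z)-\nu(z')|\le A(\tau/r(x))^{1/2}$ for $z,z'\in\partial\Omega\cap\mathbb B(x,8\tau)$.
3. $|\Omega|\le A|\partial\Omega|$, and for $0<\sigma\le1$ the subsets $\{\delta\le\sigma\}$ and $\{r<\sigma\}$ of $\Omega$ satisfy
$$\big||\{\delta\le\sigma\}|-\sigma|\partial\Omega|\big|+|\{r<\sigma\}|\le A\sigma^2|\partial\Omega|.$$

A sequence of $A$-admissible domains $\Omega_i$ is *thin* if $|\{x\in\Omega_i:\beta(x,\tau)>\eta\}|/|\partial\Omega_i|\to0$ for all $\tau,\eta>0$.

A dyadic decomposition in condition 3 gives
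$$\int_{\{r<t\}}\frac{dx}{r}\le Ct|\partial\Omega|\quad(t\le1),\qquad \int_\Omega\frac{dx}r\le C|\partial\Omega|. \tag{2}$$

**Lemma 2.3.**

(a) The domains $\varepsilon^{-1}\mathcal T^\varepsilon$ are admissible with a common constant, and thin as $\varepsilon\to0$.

(b) Smooth convex domains of inradius one are $A(n)$-admissible. A sequence of them is thin if the diameters tend to infinity.

In both cases $\lambda_1$ is bounded below and $|\partial\Omega|/|\Omega|$ is bounded above.

*Proof.* (a) The sets $\varepsilon^{-1}(\mathcal T^\varepsilon-y)$ converge locally in $C^\infty$ to $\mathsf T_yB\times F_y$, uniformly in $y$. Hence $\beta(\cdot,\tau)\to0$ uniformly, and balls of a fixed radius $r_0$ touch every boundary point from both sides. Also $|\Omega|$ and $|\partial\Omega|$ are both comparable to $\varepsilon^{-d}$.

Conditions 1–3 follow in normal coordinates at the boundary, with $Y$ a cut-off extension of $\nu$ and $r\ge\min(r_0,1)$. Every point is within a bounded distance of an exterior ball of radius $r_0$, so Poincaré's inequality bounds $\lambda_1$ below.

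(b) Let $x\in\mathbb B(c,\varrho)\subset\Omega$ with $\varrho\ge r(x)/2$. Convexity gives $(z-c)\cdot\nu(z)\ge\varrho$ on $\partial\Omega$, so we take $Y(y)=(y-c)/\varrho$. For $|z-x|<8\tau$ it also gives
$$|\nu(z)-(x-c)/\varrho|^2\le16\tau/\varrho,$$
which is condition 2. The volume bound in condition 1 holds because the inner $\sigma$-layer of a convex set has volume at most $\sigma$ times its perimeter.

The set $\Omega_\sigma=\{\delta>\sigma\}$ contains a translate of $(1-\sigma)\Omega$, so
$$(1-\sigma)^{n-1}|\partial\Omega|\le|\partial\Omega_\sigma|\le|\partial\Omega|.$$
Moreover $r\ge\sigma$ on $\Omega_\sigma+\mathbb B_\sigma$, and this set has volume at least $|\Omega_\sigma|+\sigma|\partial\Omega_\sigma|$ by Steiner's formula. With the coarea formula this proves condition 3. The bounds $\lambda_1\ge\pi^2/4$ and $|\partial\Omega|\le n|\Omega|$ are classical.

Finally let $p\pm Le$, $|e|=1$, be the endpoints of a diameter. If $x\in(1-t)\Omega+tp$, then $x\pm tLe\in\overline\Omega$, whence $\beta(x,\tau)\le8\tau/(tL)$. The remaining points have volume at most $nt|\Omega|$. This proves thinness. □

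## 3 Main Results

We obtain (1) with an additional boundary term:
$$m\le c_n|\Omega|\lambda_m^{n/2}-c\,|\partial\Omega|\lambda_m^{(n-1)/2}. \tag{3}$$
This inequality is invariant under scaling.

**Theorem 3.1.** *Consider a massive waveguide over $B$. Suppose that $d\ge2$, or that $d=1$ and every fibre satisfies Pólya's conjecture. Then there are $\varepsilon_0,c>0$ such that (3) holds on $\mathcal T^\varepsilon$ for all $m\ge1$ and all $\varepsilon<\varepsilon_0$.*

The case $d=1$ includes strips of variable width around any closed plane curve. By [FLPS23] it also includes round tubes of variable radius around any closed curve in $\mathbb R^n$.

**Theorem 3.2.** *For each $n\ge2$ there are $C,c>0$ such that (3) holds on every bounded convex domain $\Omega\subset\mathbb R^n$*

*(a) for all $m$ with $\lambda_m\ge Cr_\Omega^{-2}$;*

*(b) for all $m\ge1$, if $\Omega$ contains a flat disc of dimension $\min(2,n-1)$ and radius $Cr_\Omega$.*

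**Corollary 3.3.** *There are absolute constants $m_0$ and $C$ such that every bounded convex domain in the plane satisfies $\lambda_m>4\pi m/|\Omega|$ for all $m\ge m_0$, and for all $m\ge1$ if $\operatorname{diam}\Omega\ge Cr_\Omega$.*

Applied to perturbations of a flat ellipsoid, Theorem 3.2(b) gives a non-empty $C^2$-open set of domains satisfying (1), in every dimension.

We do not prove the full conjecture for convex plane domains. What remains is a compact family of shapes and finitely many indices. Our constants come from compactness arguments and are not explicit.

These results rest on the following Weyl law. Put
$$N(\mu)=\#\{m:\lambda_m\le\mu^2\},\qquad E(\mu)=N(\mu)-c_n|\Omega|\mu^n,\qquad Z=|\partial\Omega|\mu^{n-1}.$$

**Theorem 3.4.**

*(a) On $A$-admissible domains, $|E(\mu)|\le C(n,A)Z$ for all $\mu>0$.*

*(b) If $\Omega_i$ is thin and $\mu_i\to\infty$, at any rate, then $E_i(\mu_i)/Z_i\to-c_{n-1}/4$.*

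By scaling and approximation, (a) holds for all bounded convex domains, with a constant depending only on $n$.

## 4 Local Spectral Estimates

Let $H$ be the Dirichlet Laplacian, $P=\sqrt H$, and $P_0=\sqrt{-\Delta}$ on $\mathbb R^n$. Let $\psi_m$ be real orthonormal eigenfunctions, extended by zero, and $\mu_m=\sqrt{\lambda_m}$. We fix the weight $w(s)=(1+|s|)^{-2n-4}$.

Two standard facts are used throughout. First, the Dirichlet heat kernel is dominated by the free one, so
$$\sum_{\mu_m\le\mu}\psi_m(x)^2\le C_n\mu^n. \tag{4}$$
Second, waves have *finite propagation speed*. If $g$ is even and $\hat g\in L^2$ is supported in $[-\tau,\tau]$, then $g(P)$ enlarges supports by at most $\tau$. It agrees with $g(P_0)$ on functions supported in $\{\delta>\tau\}$.

In this section $\Omega$ is bounded and smooth, and there is a vector field $Y$ on $\mathbb B_8$ with
$$|Y|+|\nabla Y|\le\Lambda,\qquad Y\cdot\nu\ge1\text{ on }\partial\Omega\cap\mathbb B_8,\qquad|\{\delta\le\sigma\}\cap\Omega\cap\mathbb B_8|\le\Lambda\sigma\quad(\sigma>0). \tag{5}$$
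Implied constants depend on $n$, $\Lambda$ and fixed test functions.

### 4.1 Spectral Clusters

For $p\in\mathbb N$ let $I_p=\{m:p-1\le\mu_m<p\}$, and let $\Pi_p$ be the corresponding spectral projection. For smooth boundaries, estimates (i) and (ii) below go back to [HT02] and [Gri02]. We need their dependence on (5) only. Our proof of (ii) uses a Morawetz multiplier, as in [PV99].

**Lemma 4.1.**

(i) $\|\partial_\nu\Pi_pu\|_{L^2(\partial\Omega\cap\mathbb B_7)}\lesssim p\|u\|$.

(ii) $\sum_{m\in I_p}\psi_m(x)^2\lesssim p^{n-1}$ for $x\in\mathbb B_6$.

(iii) $\sum_{m\in I_p}\big(\|\nabla\psi_m\|^2_{L^2(\mathbb B_5)}+\|\partial_\nu\psi_m\|^2_{L^2(\partial\Omega\cap\mathbb B_4)}\big)\lesssim p^{n+1}$.

*Proof.* For real $v\in H^2\cap H^1_0$ and $g=(H-p^2)v$, integration by parts gives, for any smooth vector field $X$ and function $q$,
$$\int_{\partial\Omega}X\cdot\nu\,|\partial_\nu v|^2=\int_\Omega 2\nabla X(\nabla v,\nabla v)-\operatorname{div}X\,(|\nabla v|^2-p^2v^2)-2g\,X\cdot\nabla v, \tag{6}$$
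$$\int_\Omega q\,(|\nabla v|^2-p^2v^2)=\int_\Omega qgv+\tfrac12v^2\Delta q. \tag{7}$$
Let $u=\Pi_pu$, so that $\|\nabla u\|+\|(H-p^2)u\|\le3p\|u\|$. Identity (6) for $u$, with $X$ a cut-off of $Y$, proves (i).

For (ii) let $v=\chi u$, where $\chi\in C_c^\infty(\mathbb B_7)$ equals one on $\mathbb B_{13/2}$. Then $\|g\|+\|\nabla v\|+\|\partial_\nu v\|\lesssim p\|u\|$. With a constant $M\ge1$ put
$$R=M/p,\qquad\phi(y)=(R^2+|y-x|^2)^{1/2},\qquad X=\nabla\phi,\qquad q_0=R^2\phi^{-3}.$$
Then $|X|\le1$ and $\nabla X\ge q_0$. Both $q=q_0$ and $q=\operatorname{div}X$ satisfy $|q|\le n/R$ and $|\Delta q|\le C_nR^{-2}q_0$. Combining (6) with (7) for these two functions gives
$$p^2\int q_0v^2\le Cp^2\|u\|^2+C_nR^{-2}\int q_0v^2.$$
For large $M=M(n)$ the last term is absorbed. Since $q_0\lesssim1$ where $\chi\ne1$, we obtain $\int q_0u^2\lesssim\|u\|^2$.

Apply this to $\tilde u=e^{H/p^2}u$. If $k$ is the free heat kernel at time $p^{-2}$, centred at $x$, then
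$$|u(x)|^2\le\Big(\int k|\tilde u|\Big)^2\le\int\frac{k^2}{q_0}\int q_0\tilde u^2\lesssim p^{n-1}\|u\|^2.$$
This is (ii).

Finally, Caccioppoli's inequality and (6), applied to a single eigenfunction, bound each summand in (iii) by $Cp^2\|\psi_m\|^2_{L^2(\mathbb B_6)}$. Now use (ii). □

Fix a unit vector $e$ and a real $\chi\in C_c^\infty(\mathbb B_2)$ equal to one on $\mathbb B_1$. For $\mu\ge1$ put $h=1/\mu$ and $D=-ie\cdot\nabla$ on $\mathbb R^n$. The next lemma says that few states have small momentum in the direction $e$.

**Lemma 4.2.** *Let $h^{1/2}\le\theta\le1$ and $b(s)=\theta^2/(\theta^2+s^2)$. Then*
$$\sum_mw(\mu_m-\mu)\,\|b(hD)\chi\psi_m\|^2\lesssim\theta^{1/2}\mu^{n-1}.$$

*Proof.* Put $\sigma=\theta^{1/2}$, and let $\chi_1=\chi\min\{1,(\delta/\sigma-1)_+\}$ on $\Omega$, extended by zero. By (5) and Lemma 4.1(ii), the part $\chi-\chi_1$ contributes $O(\sigma\mu^{n-1})$.

Convolving $w$ with a suitable non-negative Schwartz function gives a function $G$ comparable to $w$, with $\hat G$ supported in $[-\frac12,\frac12]$. Then
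$$w(s-\mu)\lesssim g(s):=G(\sigma(s-\mu))+G(\sigma(-s-\mu)),$$
and $\chi_1g(P)\chi_1=\chi_1g(P_0)\chi_1$ by finite propagation speed. So the contribution of $\chi_1$ is bounded by a constant times
$$\iint b(h\zeta\cdot e)^2\,|\hat\chi_1(\zeta-\xi)|^2\,g(|\xi|)\,d\xi\,d\zeta.$$
We have $b(h\zeta\cdot e)\le b(h\xi\cdot e)+h|\zeta-\xi|/\theta$ and $\|\nabla\chi_1\|\lesssim1/\sigma$. The mean of $b(h\xi\cdot e)^2$ over the sphere $|\xi|=s$ is $O(\theta\mu/s)$. Hence the integral is
$$\lesssim\sigma^{-1}\mu^{n-1}\big(\theta+h^2\theta^{-2}\sigma^{-2}\big)\lesssim\theta^{1/2}\mu^{n-1}.\qquad\square$$

### 4.2 A Sum Rule

Call a Schwartz function $f$ *oscillating* if $\operatorname{supp}\hat f\subset[-1,1]\setminus\{0\}$. For such $f$, the diagonal of $f(P-\mu)$ detects waves that return to their starting point. In a nearly cylindrical region most waves drift along the axis instead. The following estimate makes this quantitative.

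**Proposition 4.3.** *Let $f$ be oscillating, and suppose $|e\cdot\nu|\le\beta$ on $\partial\Omega\cap\mathbb B_8$. Then for $\mu\ge1$*
$$\int_{\mathbb B_1}\Big|\sum_mf(\mu_m-\mu)\psi_m(x)^2\Big|\,dx\lesssim\mu^{n-1}(\beta+\mu^{-1})^{1/12}.$$

*Proof.* By Lemma 4.1(ii) we may assume $\theta:=(\beta+h)^{1/3}\le1$. It suffices to bound $\sum_mf(\mu_m-\mu)\langle\psi_m,\varphi\psi_m\rangle$ for measurable $\varphi$ with $|\varphi|\le1_{\mathbb B_1\cap\Omega}$.

*Step 1: reduction.* Let $a(s)=s/(\theta^2+s^2)$, so that $1=b(s)+sa(s)$, $|a|\le\theta^{-1}$ and $|a'|\le\theta^{-2}$. Let $Q=\varphi\,a(hD)\chi$, acting in $L^2(\Omega)$. Since $\psi_m\in H^1(\mathbb R^n)$,
$$\varphi\psi_m=\varphi\,b(hD)\chi\psi_m+h\varphi\,a(hD)\big((D\chi)\psi_m\big)+hQD\psi_m.$$
By Cauchy–Schwarz and Lemmas 4.1 and 4.2, the first two terms contribute $O((\theta^{1/4}+h/\theta)\mu^{n-1})$.

The function $f$ has a Schwartz antiderivative $f_1$. Define an entire function $\Phi$ by
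$$\Phi(s^2)=f_1(s-\mu)+f_1(-s-\mu).$$
For $s\ge0$ we have
$$|\Phi^{(j)}(s^2)|\lesssim\frac{w(s-\mu)}{(\mu+s)^j}\quad(j=0,1,2),\qquad|2\Phi'(s^2)-hf(s-\mu)|\lesssim h^2w(s-\mu). \tag{8}$$
For $s\ge\mu/2$ this follows by differentiation. For $s\le\mu/2$ all derivatives of $\Phi$ are $O(\mu^{-\infty})$. By (8) and Lemma 4.1, the third term therefore contributes
$$J=2\sum_m\Phi'(\lambda_m)\langle\psi_m,QD\psi_m\rangle,$$
up to an error $O(h\theta^{-1}\mu^{n-1})$.

*Step 2: the sum rule.* Let $S$ be multiplication by $x\cdot e$, and write $S_{lm}=\langle\psi_l,S\psi_m\rangle$, and likewise for $D$ and $Q$. Green's formula gives identities of Rellich type (cf. [Bar06]):
$$(\lambda_l-\lambda_m)S_{lm}=-2iD_{lm},\qquad(\lambda_l-\lambda_m)^2S_{lm}=2C_{lm},\qquad C_{lm}=\int_{\partial\Omega}e\cdot\nu\;\partial_\nu\psi_l\,\partial_\nu\psi_m.$$
Define $R$ by
$$\Phi(\lambda')=\Phi(\lambda)+\Phi'(\lambda)(\lambda'-\lambda)+R(\lambda,\lambda')(\lambda'-\lambda)^2.$$
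Then $[S,\Phi(H)]_{lm}=2i\Phi'(\lambda_m)D_{lm}-2R(\lambda_m,\lambda_l)C_{lm}$. Since $\Phi(H)$ is trace class, cyclicity of the trace yields
$$iJ=\operatorname{tr}\big([Q,S]\Phi(H)\big)+2\sum_{m,l}R(\lambda_m,\lambda_l)\,Q_{ml}\,C_{lm}. \tag{9}$$
As $[Q,S]=-ih\,\varphi\,a'(hD)\chi$, the trace is $O(h\theta^{-2}\mu^{n-1})$.

*Step 3: the boundary term.* For fixed $m$, the function $s\mapsto R(\lambda_m,s^2)$ is even, entire of exponential type at most one, and $O(s^{-2})$. The function $\sum_lQ_{ml}\psi_l=\overline{Q^*\psi_m}$ is supported in $\mathbb B_2$. By the Paley–Wiener theorem and finite propagation speed, the series $\sum_lR(\lambda_m,\lambda_l)Q_{ml}\psi_l$ is supported in $\mathbb B_3$. It converges in $H^2(\Omega)$. So in (9) we may restrict the integral defining $C_{lm}$ to $\partial\Omega\cap\mathbb B_4$. Call the result $C'_{lm}$.

Lemma 4.1(i) and (iii) give
$$\sum_{m\in I_p,\ l\in I_q}|C'_{lm}|^2\lesssim\beta^2q^2p^{n+1},$$
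and the same bound with $p$ and $q$ exchanged. For $m\in I_p$ and $l\in I_q$, (8) gives
$$|R(\lambda_m,\lambda_l)|\lesssim\frac{w(p-\mu)+w(q-\mu)}{\mu\,(\mu+p+q)\,(1+|p-q|)}.$$
Here one uses the bound on $\Phi''$ if $|p-q|\le1$ or $p+q\le\mu/2$, and the definition of $R$ otherwise.

Consider the part with $w(p-\mu)$. Apply Cauchy–Schwarz in each block and then in $q$. Since $\|\Pi_pQ\|_{\rm HS}\lesssim\theta^{-1}p^{(n-1)/2}$, this part of the double sum is
$$\lesssim\frac\beta\mu\sum_pw(p-\mu)\,p^{(n+1)/2}\,\|\Pi_pQ\|_{\rm HS}\lesssim\frac\beta\theta\,\mu^{n-1}.$$
The part with $w(q-\mu)$ is treated symmetrically, using $\|Q\Pi_q\|_{\rm HS}\lesssim\theta^{-1}q^{(n-1)/2}$.

The total is $O\big((\theta^{1/4}+h\theta^{-2}+\beta\theta^{-1})\mu^{n-1}\big)=O(\theta^{1/4}\mu^{n-1})$. □

## 5 High Energies

In this section all domains are $A$-admissible. After dilation, condition 1 of Definition 2.2 becomes (5). Hence, for $\mu\tau\ge1$,
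$$\sum_mw(\tau(\mu_m-\mu))\,\psi_m(x)^2\lesssim\frac{\mu^{n-1}}{\min(\tau,r(x))}. \tag{10}$$
Indeed, use Lemma 4.1(ii) at the scale $\min(\tau,r(x))$ if this is at least $1/\mu$, and (4) otherwise. By (2),
$$\sum_mw(\mu_m-\mu)\lesssim Z\qquad(\mu\ge1). \tag{11}$$

### 5.1 The Smoothed Counting Function

Extend $N$ and $E$ to odd functions on $\mathbb R$. Fix an even real Schwartz function $\rho$ such that $\hat\rho=1$ near zero and $\operatorname{supp}\hat\rho\subset[-1,1]$. Put
$$E_\tau=E*\tau\rho(\tau\,\cdot),\qquad W_f(\tau,\mu)=\int_{\mathbb R}f(\tau(s-\mu))\,dE(s).$$
For $\tau'<\tau$ we have $E_\tau(\mu)-E_{\tau'}(\mu)=W_f(\tau,\mu)$, with an oscillating $f$ depending only on $\tau'/\tau$. Also
$$E(\mu)-E_\tau(\mu)=\int_{\mathbb R}K(\tau(s-\mu))\,dE(s),\qquad K(s)=1_{s\le0}-\int_s^\infty\rho. \tag{12}$$
The function $K$ is rapidly decreasing and upper semicontinuous, and $\int K=0$.

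**Lemma 5.1.** *Let $f$ be oscillating.*

*(a) If $1/\mu\le\tau\le1$, then $|W_f(\tau,\mu)|\lesssim\big(\tau^{1/96}+(\mu\tau)^{-1/12}\big)Z$.*

*(b) Along a thin sequence with $\mu\to\infty$, $W_f(\tau,\mu)/Z\to0$ for each fixed $\tau>0$.*

*Proof.* With $g(s)=f(\tau(s-\mu))+f(\tau(-s-\mu))$ we have
$$W_f=\int_\Omega k(x)\,dx,\qquad k(x)=g(P)(x,x)-g(P_0)(x,x).$$
By finite propagation speed, $k=0$ on $\{\delta>\tau\}$. All moments of $f$ vanish, so $g(P_0)(x,x)=O(\tau^{-n})$. By (4), the term $f(\tau(-P-\mu))(x,x)$ is also $O(\tau^{-n})$.

For $t\le1$ and $\eta>0$ let $\mathcal G=\{x:r(x)\ge t,\ \beta(x,\tau)\le\eta\}$. Choose a maximal $\tau$-separated subset of $\mathcal G\cap\{\delta\le\tau\}$. The balls of radius $\tau/2$ about its points are disjoint. Each contains a subset of $\Omega\cap\{\delta\le2\tau\}$ of volume $\gtrsim\min(\tau,t)^n$. So there are at most $C(\tau/t)\,\tau^{1-n}|\partial\Omega|$ points, where $C(\cdot)$ denotes a non-decreasing function.

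We apply Proposition 4.3, rescaled, on the ball of radius $\tau$ about each of these points, and (10) outside $\mathcal G$. This gives
$$|W_f|\le C(\tau/t)\Big(\eta+\frac1{\mu\tau}\Big)^{1/12}Z+C\mu^{n-1}\int_{\Omega\setminus\mathcal G}\frac{dx}{\min(\tau,r)}.$$
By condition 3 and (2), the set $\{r<t\}$ contributes $O\big((t^2/\tau+\min(t,\tau))|\partial\Omega|\big)$ to the integral.

For (a), take $t=\tau^{3/4}$ and $\eta=A\tau^{1/8}$. Then $\mathcal G=\{r\ge t\}$ by condition 2, since $n\ge2$. For (b), first pass to the limit along the sequence, then let $\eta\to0$, and finally $t\to0$. □

*Proof of Theorem 3.4(a).* For $\mu\le1$ use (4). For $\mu>1$, (11) and (12) give $|E(\mu)-E_1(\mu)|\lesssim Z$. Choose a dyadic $\tau$ with $1\le\mu\tau<2$. Summing Lemma 5.1(a) over dyadic scales gives $|E_1(\mu)-E_\tau(\mu)|\lesssim Z$.

Finally, $E_\tau(\mu)=\int_\Omega(g(P)-g(P_0))(x,x)\,dx$ with $g=1_{[-\mu,\mu]}*\tau\rho(\tau\,\cdot)$. The integrand is $O(\mu^n)$ by (4) and vanishes for $\delta>\tau$. So $|E_\tau(\mu)|\lesssim Z$. □

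**Lemma 5.2.** *Along any sequence of $A$-admissible domains with $\mu\to\infty$, and for $0<\tau\le1$,*
$$\limsup\big|E_\tau(\mu)/Z+c_{n-1}/4\big|\lesssim\tau^{1/96}.$$

*Proof.* We first check that, uniformly in the domain,
$$\operatorname{tr}e^{-tH}=\frac{|\Omega|}{(4\pi t)^{n/2}}-\frac{|\partial\Omega|}{4(4\pi t)^{(n-1)/2}}\,(1+o(1))\qquad(t\to0). \tag{13}$$
The heat kernel on the diagonal equals $(4\pi t)^{-n/2}(1-q_t(x))$. Here $q_t(x)\le Ce^{-c\delta(x)^2/t}$ is the probability that the Brownian bridge from $x$ to $x$ leaves $\Omega$.

The set $\{r<t^{1/3}\}$ has volume $o(\sqrt t)\,|\partial\Omega|$. Consider any other point with $\delta(x)=O(\sqrt t)$. By condition 2, the normal has oscillation $o(1)$ within distance $t^{2/5}$ of $x$. So at the scale $\sqrt t$ the domain converges to a half-space, and $q_t(x)=e^{-\delta(x)^2/t}+o(1)$. Condition 3 gives $\int_\Omega e^{-\delta^2/t}\,dx=\frac12\sqrt{\pi t}\,|\partial\Omega|(1+o(1))$, and (13) follows.

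By Theorem 3.4(a), the functions $u\mapsto E(\mu u)/Z$ are bounded by $C|u|^{n-1}$. By (13) and uniqueness of Laplace transforms, they converge weakly to $-\frac14c_{n-1}\operatorname{sgn}(u)|u|^{n-1}$.

Fix a large $L$ and choose $\tau'=2^{-j}\tau$ with $L\le\mu\tau'<2L$. The weak convergence shows that all limit points of $E_{\tau'}(\mu)/Z$ tend to $-c_{n-1}/4$ as $L\to\infty$. By Lemma 5.1(a),
$$|E_\tau(\mu)-E_{\tau'}(\mu)|\lesssim(\tau^{1/96}+L^{-1/12})Z.$$
Let $L\to\infty$. □

### 5.2 Thin Domains

*Proof of Theorem 3.4(b).* Fix $\tau<1<T$. By Lemma 5.1(b), $E_T(\mu)-E_\tau(\mu)=o(Z)$.

Choose a Schwartz function $K_+\ge|K|$ with $\hat K_+$ supported in $[-1,1]$. Since $dN\ge0$, (12) gives
$$|E(\mu)-E_T(\mu)|\le\int K_+(T(s-\mu))\,dE(s)+CZ/T.$$
We can write $K_+(T\,\cdot)=K_+(T\,\cdot)*\rho+f(T\,\cdot)$ with $f$ oscillating. The first summand is $O(w/T)$, so it contributes $O(Z/T)$ by (11). The second contributes $o(Z)$ by Lemma 5.1(b). With Lemma 5.2 we obtain
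$$\limsup|E(\mu)/Z+c_{n-1}/4|\lesssim\tau^{1/96}+1/T.$$
Let $\tau\to0$ and $T\to\infty$. □

### 5.3 Convex Domains of Bounded Eccentricity

Here we cannot rule out a contribution from periodic trajectories. We show that it is smaller than the boundary term.

**Proposition 5.3.** *Let $\Omega_i$ be smooth convex domains of inradius one that converge in the Hausdorff distance to a bounded convex domain $\Omega$. If $\mu_i\to\infty$, then $\liminf E_i(\mu_i)/Z_i<0$.*

*Proof.* We drop the index $i$ from spectral quantities, and put $h=1/\mu$, $U(t)=e^{-itP}$ and $\operatorname{Op}(a)=a(x,-ih\nabla)$. See [Zwo12] for the semiclassical calculus. For $\gamma=(x,\omega)\in\Omega\times S^{n-1}$, let $\ell(\gamma)$ be the length of the chord of $\Omega$ through $x$ in the direction $\omega$.

Let $a\in C_c^\infty(\Omega\times(\mathbb R^n\setminus\{0\}))$. As long as the straight rays from $\operatorname{supp}a$ stay in $\Omega$,
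$$U(t)\operatorname{Op}(a)=e^{-itP_0}\operatorname{Op}(a)+O(h^\infty) \tag{14}$$
in the Hilbert–Schmidt norm, uniformly in $i$. This follows from finite propagation speed, applied in short time steps.

*Step 1: a limit measure.* By (11), along a subsequence there is a positive measure $\mathfrak m$ on $\Omega\times S^{n-1}\times\mathbb R$ such that
$$h^{n-1}\sum_mg(\mu_m-\mu)\langle\psi_m,\operatorname{Op}(a)\psi_m\rangle\to\int a(\gamma)g(s)\,d\mathfrak m$$
for $a\in C_c^\infty(\Omega\times\mathbb R^n)$ and continuous, rapidly decreasing $g$. The same holds for $a=1$. Indeed, no mass reaches $\partial\Omega$ by (10) and (2), and none escapes to infinite frequency because $\|h\nabla\psi_m\|=h\mu_m$.

Suppose $g$ is Schwartz and $\hat g$ is supported in $(-\tau,\tau)$, where $\tau$ is the distance from the spatial support of $a$ to $\partial\Omega$. Then we may replace $P$ by $P_0$, and obtain
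$$\int ag\,d\mathfrak m=(2\pi)^{-n}\int a\,d\gamma\int g\,ds. \tag{15}$$
Taking $g\ge0$, we see that $d\mathfrak m=(2\pi)^{-n}d\gamma\,d\mathfrak m_\gamma(s)$, where $\sup_s\mathfrak m_\gamma([s,s+1])<\infty$ for almost every $\gamma$.

*Step 2: no return before time $2\ell$.* Fix $\gamma=(x,\omega)$, and let $g(s)=\int f(t)e^{-its}dt$ with $f\in C_c^\infty((0,2\ell(\gamma)))$. Choose points $x-t_0\omega$ and $x+t_1\omega$ of $\Omega$ so near the ends of the chord that $f$ is supported in $(0,2L)$, where $L=t_0+t_1$.

The Fourier transform of $\tilde g(s)=e^{iLs}g(s)$ is compactly supported in $(-L,L)$, and
$$g(P-\mu)=e^{i\mu L}\,U(t_0)\,\tilde g(P-\mu)\,U(t_1).$$
Let $a$ be real and supported close to $\gamma$. By (14), $U(t_1)\operatorname{Op}(a)$ and $U(-t_0)\operatorname{Op}(a)$ are localised near the two chosen points, whose distance is $L$. Up to $O(h^\infty)$, the operator $\tilde g(P-\mu)$ equals its even extension in $P$, which propagates over a distance less than $L$. Hence $\int a^2g\,d\mathfrak m=0$.

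Negative times follow by complex conjugation, and small times are covered by (15). A countable dense set of test functions then shows, for almost every $\gamma$,
$$\int g\,d\mathfrak m_\gamma=\int g\,ds \tag{16}$$
for all Schwartz $g$ with $\hat g$ supported in $(-2\ell,2\ell)$. By dilation and mollification of $\hat g$, (16) extends to continuous $g=O(s^{-2})$ with $\hat g$ supported in $[-2\ell,2\ell]$.

*Step 3: Beurling's majorant.* There is a smooth function $M_\ell\ge1_{s\le0}$ with Fourier transform supported in $[-2\ell,2\ell]$, such that $M_\ell-1_{s\le0}$ is $O(s^{-2})$, has integral $\pi/(2\ell)$, and vanishes only on $(\pi/\ell)\mathbb Z$ [Vaa85]. Put
$$\kappa(\gamma)=\int(M_\ell-1_{s\le0})\,d\mathfrak m_\gamma\ge0.$$
If $\tau<2\ell$, we may apply (16) to $K(\tau s)+M_\ell(s)-1_{s\le0}$, which gives
$$\int K(\tau s)\,d\mathfrak m_\gamma=\frac{\pi}{2\ell}-\kappa(\gamma).$$
If $\tau\ge2\ell$, the left side is $O(1/\ell)$. This follows from (16) applied to a band-limited majorant of $w(\ell s)$.

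The integral of $1/\ell$ over $x\in\Omega$ is the area of the projection of $\Omega$ along $\omega$. By Cauchy's formula, $1/\ell$ is therefore integrable and
$$(2\pi)^{-n}\int\frac{\pi}{2\ell}\,d\gamma=\frac{c_{n-1}}4|\partial\Omega|.$$
This is exactly the size of the boundary term in Lemma 5.2. We insert these facts in (12), use the upper semicontinuity of $K$, and let $\tau\to0$. Along the subsequence this gives
$$\limsup h^{n-1}E(\mu)\le-(2\pi)^{-n}\int\kappa\,d\gamma.$$
It remains to exclude that $\kappa=0$ almost everywhere.

*Step 4: equality would force reflection straight back.* Suppose $\kappa=0$ almost everywhere. Then $e^{2i\ell(\gamma)s}=1$ almost everywhere with respect to $\mathfrak m$.

Choose $z\in\partial\Omega$ with a unique normal $\nu$, and a unit vector $\omega\ne\nu$ with $\omega\cdot\nu>0$. Let $\gamma_0$ lie on the chord that ends at $z$ in the direction $\omega$, and write $\ell=\ell(\gamma_0)$. Since $\omega$ is not a normal at $z$, there is $c\in\Omega$ such that $e=c-z$ satisfies $e\cdot\omega>0$. By convexity, $e\cdot\nu\le0$ on $\partial\Omega_i$ in a fixed neighbourhood of $z$, for large $i$.

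Let $\eta>0$ be small. Take a real Schwartz function $\Theta\ne0$ with $\hat\Theta$ supported in $(-\eta,\eta)$. Take a real $a$ with $a(\gamma_0)\neq0$, supported near $\gamma_0$, and put $\Gamma=\Theta(P-\mu)\operatorname{Op}(a)$. On the support of $\mathfrak m$,
$$|e^{-2i\ell s}-1|\le2|\ell-\ell(\gamma)||s|,$$
and the chord length is continuous. So, by (15), if the support of $a$ is small enough and $i$ is large,
$$\|(e^{2i\ell\mu}U(2\ell)-1)\Gamma\|_{\rm HS}\le\eta\|\Gamma\|_{\rm HS}.$$
Moreover $\|(h^2H-1)\Gamma\|_{\rm HS}=O(h)\|\Gamma\|_{\rm HS}$. By (14), the range of $\Gamma$ is microlocalised within $2\eta$ of $\gamma_0$.

Expanding the Hilbert–Schmidt norms in a basis, we find a unit vector in the range of $\Gamma$ with these three properties, up to a constant factor. Now let $\eta\to0$ along a further subsequence. We obtain unit vectors $v_i$ with semiclassical measure $\delta_{\gamma_0}$, such that
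$$\|(h^2H-1)v_i\|\to0,\qquad\|(e^{2i\ell\mu}U(2\ell)-1)v_i\|\to0.$$

The functions $u(t)=U(t)v_i$ solve the Dirichlet wave equation. Their energy density $\mathcal E=\frac{h^2}2(|\partial_tu|^2+|\nabla u|^2)$ has total mass tending to one. Shift time so that the ray reaches $z$ at $t=0$. By (14), $\mathcal E(t)$ concentrates at $z+t\omega$ for $-\ell<t<0$. By the asymptotic periodicity, it concentrates at $z+(t-2\ell)\omega$ for $\ell<t<2\ell$.

Energy moves with speed at most one, and it has to travel from $z$ to $z-\ell\omega$ in time $\ell$. Therefore
$$\mathcal E(t)\text{ concentrates at }z-|t|\omega\qquad\text{for }|t|<\ell. \tag{17}$$

Fix a small $t_0>0$ and cut off the Cauchy data at time $-t_0$ near $z-t_0\omega$. This changes the solution by $o(1)$ in energy. For $|t|\le t_0$ the new solution is supported in $\mathbb B(z,4t_0)$, and integration by parts gives
$$\frac{d^2}{dt^2}\int(y\cdot e)\,\mathcal E(t,y)\,dy=-\frac{h^2}2\int_{\partial\Omega_i}e\cdot\nu\,|\partial_\nu u|^2\ge0.$$
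By (17), these convex functions of $t$ converge to $z\cdot e-|t|\,\omega\cdot e$. This limit is not convex, a contradiction. □

## 6 Bounded Energies

### 6.1 The Adiabatic Limit

For a bounded domain $F\subset\mathbb R^{n-d}$, the number of states of the cylinder $\mathbb R^d\times F$ below $\mu^2$, per unit volume of the base, is
$$\mathcal N_F(\mu)=c_d\sum_j(\mu^2-\lambda_j(F))_+^{d/2}.$$
The following is a strict form of the inequality of Berezin and Li–Yau [Ber72, LY83], as used for products in [Lap97].

**Lemma 6.1.** *If $d\ge2$, or if $d=1$ and $F$ satisfies Pólya's conjecture, then $\mathcal N_F(\mu)<c_n|F|\mu^n$ for all $\mu>0$.*

*Proof.* Put $G(t)=(\mu^2-t)_+^{d/2}$. The right-hand side equals $c_d(2\pi)^{d-n}|F|\int G(|\xi|^2)\,d\xi$. Let $\phi_j$ be orthonormal eigenfunctions of $F$.

If $d\ge2$, then $G$ is convex, and Jensen's inequality gives
$$G(\lambda_j(F))\le\int G(|\xi|^2)|\hat\phi_j|^2d\xi.$$
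This is strict once $\lambda_j(F)\ge\mu^2$, because $\hat\phi_j$ is entire and not zero. Now sum over $j$, using $\sum_j|\hat\phi_j|^2=(2\pi)^{d-n}|F|$.

If $d=1$, integrate Pólya's bound for the counting function of $F$ against $-G'(t)\,dt$. The result is strict, because the counting function vanishes near zero. □

**Lemma 6.2.** *Let $U=\mathbb R^d\times F$ with $F$ bounded and Lipschitz. Suppose that each compact subset of $U$ lies in $U_i$ for large $i$, and each compact subset of $\mathbb R^n\setminus\overline U$ is disjoint from $U_i$ for large $i$. If $\mu_i\to\mu>0$, then for $(s,v)\in U$*
$$1_{[0,\mu_i]}(P_{U_i})\big((s,v),(s,v)\big)\to c_d\sum_j(\mu^2-\lambda_j(F))_+^{d/2}\phi_j(v)^2.$$

*Proof.* Almost every Brownian bridge either stays in $U$ or leaves $\overline U$. Hence the heat kernels converge on the diagonal. These are the Laplace transforms of the local spectral measures, so those measures converge vaguely. The limiting distribution function is the right-hand side, which is continuous in $\mu$. □

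### 6.2 Conclusion

*Proof of Theorem 3.1.* If the theorem fails, there are $\varepsilon_i\to0$ and eigenvalues $\mu_i^2$ of $\Omega_i=\varepsilon_i^{-1}\mathcal T^{\varepsilon_i}$ that violate (3) with $c=1/i$. Then
$$\liminf E_i(\mu_i)/Z_i\ge0. \tag{18}$$
By Lemma 2.3 and Theorem 3.4(b), the $\mu_i$ are bounded. They are also bounded away from zero, so we may assume $\mu_i\to\mu>0$.

Parametrise $\Omega_i$ by $\varepsilon_i^{-1}y+v$, with $y\in B$ and $v\in F_y$. The volume element is $\varepsilon_i^{-d}(1+O(\varepsilon_i))\,dy\,dv$. Lemma 6.2, dominated convergence (justified by (4)) and Lemma 6.1 give
$$\frac{N_i(\mu_i)}{|\Omega_i|}\to\frac{\int\mathcal N_{F_y}(\mu)\,dy}{\int|F_y|\,dy}<c_n\mu^n. \tag{19}$$
Since $|\partial\Omega_i|/|\Omega_i|$ is bounded, this contradicts (18). □

*Proof of Theorem 3.2.* Eigenvalues, volume, perimeter and inradius are continuous under Hausdorff convergence of convex bodies. We may therefore approximate from outside and enlarge $C$, so it suffices to treat smooth convex domains. We normalise $r_\Omega=1$.

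If (a) fails, there is a sequence satisfying (18) with $\mu_i\to\infty$. If the diameters are unbounded, this contradicts Lemma 2.3(b) and Theorem 3.4(b). If they are bounded, translates of a subsequence converge by Blaschke's selection theorem, and we contradict Proposition 5.3.

If (b) fails, there is a sequence satisfying (18) in which the radii of the discs tend to infinity. By (a) we may assume $\mu_i\to\mu>0$. Centre the John ellipsoids at the origin and align them with the coordinate axes. After passing to a subsequence, the first $d$ semi-axes tend to infinity and the others stay between positive constants. Here $\min(2,n-1)\le d\le n-1$.

Let $L_i$ be the diagonal map that multiplies the first $d$ coordinates by the corresponding semi-axes and fixes the others. Along a further subsequence, $L_i^{-1}\Omega_i$ converges to a bounded convex domain $\Omega_*$. Let $F_y=\{v:(y,v)\in\Omega_*\}$. Whenever $F_y\neq\emptyset$, the domains $\Omega_i-L_i(y,0)$ converge to $\mathbb R^d\times F_y$ in the sense of Lemma 6.2.

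Either $d\ge2$, or $n=2$ and the $F_y$ are intervals. In both cases Lemma 6.1 applies. Changing variables by $L_i$, we obtain (19) as before, which contradicts (18). □

*Proof of Corollary 3.3.* For $n=2$, a flat disc of dimension one is a segment, so the second claim is Theorem 3.2(b). For the remaining domains we have $|\Omega|\le C'r_\Omega^2$. By (4), $m\le C''|\Omega|\lambda_m$, and hence $\lambda_mr_\Omega^2\ge m/(C'C'')$. So Theorem 3.2(a) applies for all $m\ge m_0$, with $m_0$ an absolute constant. □
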